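\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathbf M}
\newcommand{\wh}{\widehat}
\newcommand{\vt}{\vartheta}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tgb}{\overline{\rm t}_g}
\newcommand{\agale}{\overline{A}^{\rm mod}_g}

\begin{document}
\title{Trisecants and the Schottky problem for stable curves}
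\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the image of the compactified Torelli morphism over the complex numbers. The key result extends the trisecant criterion of Welters and Krichever to degenerate, possibly reducible, abelian varieties: a matroidal, $3$-connected stable semi-abelic pair with a symmetric theta divisor is a compactified Jacobian if and only if it has one non-trivial trisecant. The compactified Jacobians of arbitrary stable curves are exactly the boundary pairs of such pairs.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problems and results}
The Schottky problem asks which principally polarized abelian varieties lie in the image of the Torelli map $M_g\to A_g$. Following work of Fay \cite{Fay} and Gunning \cite{Gun}, Welters \cite{Wel} conjectured that an indecomposable one is a Jacobian as soon as its Kummer variety has a trisecant line. This was proved by Debarre \cite{Deb2} under a density hypothesis, and by Krichever \cite{Kri} in general.

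\medskip\noindent{\it Context.}
Alexeev (\cite{Ale1}, \cite{Ale2}) extended the Torelli map to a morphism
$$\tgb:\overline M_g\longrightarrow\agale$$
with values in the moduli space of principally polarized stable semi-abelic pairs $(G\curvearrowright P,\Theta)$. Its fibers were determined by Caporaso and Viviani \cite{CV}; see \cite{APP} for a recent second approach. Here we are concerned with its image.

The combinatorial side of this question is understood. The Delaunay pavings of compactified Jacobians are the cographic ones, which solves the tropical Schottky problem \cite{BMV}; see also \cite{Ji}. In particular compactified Jacobians lie in the matroidal locus, the common part of the second Voronoi and perfect cone compactifications \cite{MV}. But a paving does not see the continuous moduli of a pair. For these, soliton equations have been studied in the totally degenerate case, notably for irreducible rational curves (\cite{AFMS}, \cite{FM}). We know of no earlier criterion covering all stable curves.

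The difficulty with a reducible curve is that a trisecant comes from four points on a single component. It usually generates a small subgroup of $G$, and appears to say nothing about the other components or about the dual graph.

\medskip\noindent{\it The main result.}
We shall show that one trisecant nevertheless produces the whole curve. Call a matroidal pair {\it Eulerian} if $\Theta$ is symmetric on one of the open orbits of $P$. Call a pair {\it $3$-connected} if $\Theta$ is irreducible on every orbit of codimension at most one. Theorem~\ref{main} states the following.

\smallskip
{\it A $3$-connected Eulerian pair is the compactified Jacobian of a stable curve if and only if it has a non-trivial trisecant.}
\smallskip

The torus rank, the abelian part and the number of components of $P$ are arbitrary. No density hypothesis is made, and the paving is not assumed to come from a graph. When $P$ is smooth this is Krichever's theorem, which we use. The statement becomes false if either the symmetry or the $3$-connectedness is dropped (Example~\ref{ex}).

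Every stable curve is a partial normalization of one whose compactified Jacobian is $3$-connected and Eulerian. We thus obtain, in Theorem~\ref{schottky}, a description of the entire image of $\tgb$.

\smallskip
{\it A pair of dimension $g$ lies in the image of $\tgb$ if and only if it is a boundary pair of a $3$-connected Eulerian pair of dimension less than $7g$ having a non-trivial trisecant.}

\medskip\noindent{\it Overview of the paper.}
Section~\ref{statement} contains the definitions, the main theorem and two combinatorial lemmas. In Section~\ref{networks} we read the trisecant identity as the Pl\"ucker relation of a plane in $4$-space, and restate the theorem in these terms.

The proof is in Section~\ref{proofsec}. Each boundary direction of $P$ moves the plane in a pencil. The symmetry of $\Theta$ exchanges the axis and the span of this pencil, and so forces both to be given by theta functions of order one. From the axes we build a determinantal representation of the theta function. Its matrix splits into blocks, which are the vertices of a graph. We then show that each block is the space of sections of a line bundle on a smooth curve. Section~\ref{image} treats arbitrary stable curves.

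Passing from such factorizations to determinantal representations of multiaffine polynomials is an idea found in the work of Al Ahmadieh and Vinzant \cite{AV}. The phenomenon that one vertex forces a whole graph has an analogue for binary matroids, due to Seymour \cite{Sey}. The symmetric component of the compactified Jacobian of an Eulerian curve also plays a role in \cite{APP}. We do not use the results of these three papers.

\subsection{Preliminaries}
The ground field is $\C$. A {\it pair} is a principally polarized stable semi-abelic pair in the main component of $\agale$. A graph with one vertex counts as $4$-edge connected. An orientation is {\it balanced} if every vertex has as many incoming as outgoing edges.

\begin{nota}{\it Unimodular lattices.}
Let $E$ be a finite set. We denote by $x_e$ the coordinates of $\Z^E$, put $\one=(1,\dots,1)$, and identify subsets of $E$ with vectors in $\{0,1\}^E$. A lattice $\Lambda\subset\Z^E$ is {\it unimodular} if it is the kernel of a totally unimodular matrix. An example is $H_1(\Gamma,\Z)$, for an oriented graph $\Gamma$. Coordinate sections and projections of unimodular lattices are unimodular.

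The hyperplanes $x_e\in\Z$ cut $\Lambda_{\mathbb R}$ into polytopes with vertex set $\Lambda$. This paving is the {\it dicing} of $\Lambda$. Its edge vectors have entries $0,\pm1$, and its two-dimensional cells are triangles and parallelograms. See \cite{ER}, \cite{Sch}.
\end{nota}

\begin{nota}{\it Matroidal pairs.}
A {\it datum} $(B,\Lambda,b,q)$ consists of:
\begin{itemize}
\item a principally polarized abelian variety $B$, with universal cover $\C^a$ and Riemann theta function $\vt$;
\item a unimodular lattice $\Lambda\subset\Z^E$ and a linear map $\Z^E\to\C^a$, $n\mapsto b_n$;
\item a quadratic function $q:\Lambda\to\C^*$, i.e. one with trivial third differences.
\end{itemize}
A pair is {\it matroidal} if its Delaunay paving is a dicing.
\end{nota}

\begin{fact}[\cite{AN}, \cite{Ale1}, \cite{Ale2}]\label{data}
A matroidal pair is determined by a datum. The group $G$ is the extension of $B$ by $\Hom(\Lambda,\C^*)$ classified by $b$. The orbits correspond to the cells of the dicing modulo $\Lambda$. On the orbit of the cell with vertex set $\sigma$, the divisor $\Theta$ has equation
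\begin{equation}\label{theta}
\theta_\sigma(z,y)=\sum_{n\in\sigma}q(n)\,\vt(z+b_n)\,y^n,\qquad (z,y)\in\C^a\times(\C^*)^E.
\end{equation}
The pair is unchanged if $q$ is multiplied by a quadratic function which is affine on every cell, such as $\prod_e t_e^{\binom{x_e}{2}}$ with $t_e\in\C^*$.
\end{fact}

The coordinate $x_e$ defines a one-parameter subgroup $T_e\subset G$; these are the stabilizers of the orbits of codimension one. For $F\subset E$, the locus of $P$ fixed by the $T_e$ with $e\in F$ is again a matroidal pair. Its datum is the restriction to $\Lambda\cap\{x_e=0,\ e\in F\}$. We call it a {\it boundary pair}; the case $F=\emptyset$ is allowed.

\begin{fact}[\cite{Ale2}, \cite{Cap}, {\cite[Sec. 1]{CV}}]\label{jac}
Let $X$ be a stable curve with dual graph $\Gamma_X$ and normalization $X^\nu$.
\begin{enumerate}[(i)]
\item The pair $\tgb(X)$ is matroidal, with $\Lambda=H_1(\Gamma_X,\Z)$ and $B=J(X^\nu)$.
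\item Its boundary pairs are the pairs of the partial normalizations of $X$. The pair of a nodal curve is unchanged by stabilization and by normalization at separating nodes. For a disconnected curve it is the product over the connected components.
\item If $X$ has no separating node, the open orbits are the varieties $\Pic^{\underline d}X$, where $d_w=g_w-1+(\text{out-degree of }w)$ for a totally cyclic orientation of $\Gamma_X$, and $g_w$ is the geometric genus of the component $w$. On each of them $\Theta$ is the irreducible divisor $\{h^0>0\}$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Thm 1.2]{Kri}}]\label{kri}
An indecomposable principally polarized abelian variety whose Kummer variety has three distinct collinear points is the Jacobian of a smooth curve.
\end{fact}

\subsection{The abelian case}
We need to know where the points of a trisecant lie, also when $B$ is decomposable. For $u_1,\dots,u_4\in B$, denote by $[ij|kl]$ the function $\vt(z+u_i+u_j)\vt(z+u_k+u_l)$, for fixed lifts of the $u_i$. By a {\it factor} of $B$ we always mean an indecomposable principally polarized factor. The next lemma is essentially known, compare \cite{Deb1}; we include a proof.

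\begin{lemma}\label{fay}
\begin{enumerate}[(i)]
\item The functions $[12|34]$ and $[13|24]$ are proportional if and only if, in every factor of $B$, we have $u_2=u_3$ or $u_1=u_4$.
\item Suppose that $[12|34]$, $[13|24]$, $[14|23]$ satisfy a linear relation with non-zero coefficients. Then in every factor either three of the $u_i$ coincide, or all four are distinct. The second case occurs in at most one factor. That factor is a Jacobian $J(C)$, and in it the $u_i$ lie on a translate of $\pm C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by comparing divisors. It shows that the three functions are proportional in a factor exactly when three of the $u_i$ coincide there. Now three decomposable tensors satisfying a relation with non-zero coefficients are proportional in all tensor factors but at most one. In an exceptional factor they are dependent and pairwise independent. By Fact~\ref{kri} we may thus assume that $B=J(C)$, that the $u_i$ are distinct, and that $C$ has genus $a\ge2$.

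We claim that $u_i-u_j\in C-C$ for some $i\neq j$. Suppose not. Then $a\geq3$, and the systems $\mathfrak m_{ij}=|\omega_C(u_i-u_j)|$ have dimension $a-2$ and no base points. For a general effective divisor $D$ of degree $a-2$, let $D+R_{ij}$ be the member of $\mathfrak m_{ij}$ containing $D$. Restrict the relation to the curve $z+u_1+u_2\in D+C\subset W_{a-1}$. Riemann's theorem gives
$$R_{13}+R_{24}=R_{14}+R_{23}.$$
If $a=3$, then $R_{13}$ shares two of its three points with $R_{14}$ or $R_{23}$, so $u_3-u_4$ or $u_1-u_2$ lies in $C-C$. Let $a\ge4$, and let $\varphi$ be the map defined by $\mathfrak m_{13}$. By degree considerations, $\varphi$ is birational, or a ramified double cover of an elliptic normal curve, or else $a=4$ and $\varphi$ is a triple cover of a conic.

In the first two cases, monodromy is transitive on the ordered $(a-1)$-tuples of points with distinct images in a general $H\in\mathfrak m_{13}$. This follows from uniform position \cite{ACGH}, together with loops around the branch points. Each tuple lies in a member of $\mathfrak m_{14}$ or $\mathfrak m_{23}$, hence always in the same system. Any $a-2$ of its points determine that member, and we can change one point at a time; so the member contains $H$. In the third case, the map of $\mathfrak m_{14}$ or $\mathfrak m_{23}$ identifies two points in a general fiber of $\varphi$, hence factors through $\varphi$. In all cases $\mathfrak m_{13}$ equals $\mathfrak m_{14}$ or $\mathfrak m_{23}$, a contradiction.

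So we may assume $u_1,u_2\in C\subset\Pic^1C$. Put $C'=u_1+u_2-C$. Recall that $W_{a-2}+u\subset W_{a-1}$ if and only if $u\in C$. Restricting the relation to $z+u_3\in W_{a-2}$ shows that $u_4\in C$ or $u_3\in C'$. Likewise $u_3\in C$ or $u_4\in C'$. We are done unless one of the two points, say $u_3$, lies in $C\cap C'$. Then $u_1+u_2$ is a $g^1_2$ and $u_1+u_3$ is not, and we repeat the argument with $u_1,u_3$.
\end{proof}

\section{Statement of the main theorem}\label{statement}

\subsection{Eulerian pairs and trisecants}

\begin{defi}
A pair is {\it Eulerian} if it is matroidal and one of its maximal cells is centrally symmetric. A pair is {\it $3$-connected} if $\Theta$ meets every orbit of codimension at most one in an irreducible divisor.
\end{defi}

For an Eulerian pair we discard zero and repeated coordinates, move a vertex of the symmetric cell to the origin, and change the signs of some coordinates. Then $\one\in\Lambda$, and the cell has vertex set $\sigma=\Lambda\cap\{0,1\}^E$. Write $\theta=\theta_\sigma$. As $\vt$ is even and $q(\one-n)/q(n)$ has the form $c\,t^n$, we have
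\begin{equation}\label{sym}
\theta(z,y)=c\,y^{\one}\,\theta(-z-b_{\one},\,t/y).
\end{equation}
So $\Theta$ is symmetric on this orbit. Conversely, a symmetric divisor has a symmetric Newton polytope. The compactified Jacobian of a curve without separating nodes is Eulerian exactly when its dual graph has a balanced orientation, i.e. when all valences are even.

For $p\in G$, the product $\theta(\cdot+p)\theta(\cdot-p)$ is a section of $\mathcal O(2\Theta)$ on the closure of the orbit, defined up to a scalar. We denote its class by $\kappa(p)$. When $P$ is smooth, $\kappa$ is the usual Kummer map.

\begin{defi}
A {\it trisecant} is a triple $p_1,p_2,p_3\in G$ whose images under $\kappa$ are distinct and collinear. It is {\it trivial} if all the $p_i\pm p_j$ with $i\neq j$ lie in one subgroup $T_e$.
\end{defi}

Trivial trisecants carry no information: $\theta$ has degree one in $y_e$, so $\kappa$ always maps $T_e$ into a line.

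\begin{thm}\label{main}
A $3$-connected Eulerian pair of dimension $g\geq2$ is of the form $\tgb(X)$ if and only if it has a non-trivial trisecant. In this case $X$ can be chosen with $4$-edge connected dual graph.
\end{thm}

The proof occupies Section~\ref{proofsec}.

\begin{example}\label{ex}
Let $B'$ be indecomposable and not a Jacobian, with theta function $\vt'$. By Fact~\ref{jac}(i), neither of the following pairs is a compactified Jacobian.
\begin{enumerate}
\item Let $x\neq x'$ be points of a smooth curve $C$ of positive genus, let $b'\neq0$ in $B'$, and put
$$\theta=\vt_C(z)\vt'(z')+y\,\vt_C(z+x-x')\vt'(z'+b').$$
This arises from the theta function of $C/(x=x')$ by multiplying $y$ by a function of $z'$. So it inherits the trisecants of that curve. The pair is Eulerian and $\Theta$ is irreducible, but the pair is not $3$-connected.
\item Take the dicing of the plane by triangles, with abelian part $B'$ and general $b$. On the two open orbits $\Theta$ has equations $\sum_{e=1}^3\vt'(z\pm b_e)y_e^{\pm1}$. These satisfy the trisecant identities of the union of two rational curves meeting in three points. The pair is matroidal and $3$-connected, but not Eulerian.
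\end{enumerate}
\end{example}

\subsection{Some properties of symmetric cells}

\begin{lemma}\label{cell}
Let $\Lambda\subset\Z^E$ be unimodular, and let $\sigma\neq\emptyset$ be the set of $0/1$ vectors in a coset of $\Lambda$. Assume $\one-\sigma=\sigma$.
\begin{enumerate}[(i)]
\item Differences of elements of $\sigma$ generate $\Lambda$. Differences of elements with $x_e=0$ generate $\Lambda\cap\{x_e=0\}$.
\item An integral affine function whose set of values on $\sigma$ is $\{0,1\}$ equals some $x_e$ or $1-x_e$.
\item Let $\psi$ be an affine map to an abelian group which takes exactly two values on $\sigma$. If their difference has order at least $4$, possibly infinite, then $\psi$ has the same level sets on $\sigma$ as some $x_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing some $x_e$ by $1-x_e$, we may assume $0\in\sigma$, so that $\one\in\Lambda$.

(i) Every $n\in\Lambda$ is congruent modulo $2\Lambda$ to a vector with entries $0,\pm1$: subtract twice a vertex of the smallest cell containing $n/2$. Let $\gamma$ be an edge vector of the dicing, and choose such a vector $\delta\equiv\one+\gamma$. Then $\gamma$ is the difference of the elements $(\one+\delta\pm\gamma)/2$ of $\sigma$. If $x_e(\gamma)=0$, the sign of $\delta$ lets us prescribe their $e$-th coordinate. Edge vectors generate both lattices.

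(ii) We may assume that the function $\lambda$ is linear. Then $\lambda(\one)=1$, because $\lambda(\one)=\lambda(D)+\lambda(\one-D)$ for all $D\in\sigma$. Linear programming duality for totally unimodular matrices gives $\lambda=\sum c_ex_e$ on $\Lambda$, with $c_e\in\Z$ and $\sum\max(c_e,0)=\max_\sigma\lambda=1$. As $\sum c_e=1$, the claim follows.

(iii) Let the values be $0$ and $\epsilon$. By the proof of (i), every edge vector satisfies $\psi(\gamma)=\lambda(\gamma)\epsilon$ with $\lambda(\gamma)\in\{0,\pm1\}$. By the assumption on the order, $\lambda$ sums to zero around every two-dimensional cell. So it extends to a linear form on $\Lambda$. Following the edges of our cell, we see that on $\sigma$ it is the indicator function of $\{\psi=\epsilon\}$. Now apply (ii).
\end{proof}

The next lemma will show that the symmetric orbit determines the whole pair.

\begin{lemma}\label{quad}
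Let $\Gamma$ be a graph with a balanced orientation, $\Lambda=H_1(\Gamma,\Z)$ and $\sigma=\Lambda\cap\{0,1\}^E$. A quadratic function $F:\Lambda\to\C^*$ which equals $1$ on $\sigma$ has the form $\prod_e t_e^{\binom{x_e}2}$.
\end{lemma}

\begin{proof}
We write $\C^*$ additively and use induction on $\#E$. The case of a disjoint union of loops is clear. Otherwise choose edges $e\neq f$, with $e$ entering and $f$ leaving some vertex, and put $\mu=x_e-x_f$. Joining $e$ and $f$ into a single edge gives a balanced graph with cycle lattice $\ker\mu$. By induction we may assume that $F$ vanishes on $\ker\mu$, and that $\mu\neq0$. Then $\mu$ takes both values $\pm1$ on $\sigma$, and
$$F=\mu\lambda+\tbinom{\mu}{2}c,$$
with $c$ constant and $\lambda$ affine. The function $\lambda$ vanishes on $\sigma_1=\sigma\cap\{\mu=1\}$.

Fix $D\in\sigma_1$ and reverse its edges. The new orientation is balanced. Let $Z$ be the set of edges lying on no directed cycle of $\Gamma\smallsetminus\{e,f\}$; it contains $e$ and $f$. Directed cycles generate the homology of a strongly connected graph, so $\sigma_1-D$ generates $\Lambda\cap\{x_k=0,\ k\in Z\}$. Hence $\lambda$ is a combination of the functions $x_k-x_k(D)$ with $k\in Z$.

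Every other edge of $Z$ leaves a set of vertices which only $e$ and $f$ can enter. By balance, this cut either has two edges, or has four edges including $e$ and $f$. Therefore every edge of $Z$ occurs in a relation $\mu=x_k-x_{k'}$ with $x_k(D)=1$ and $x_{k'}(D)=0$. We have
$$\mu x_{k'}=\tbinom{x_k}2-\tbinom{x_{k'}}2-\tbinom\mu2,\qquad \mu(x_k-1)=\mu x_{k'}+2\tbinom\mu2.$$
So we may assume $F=\binom\mu2c$. Evaluating where $\mu=-1$ gives $c=0$.
\end{proof}

\section{Networks: a second version of the main theorem}\label{networks}

\subsection{Definition of networks}

\begin{defi}
A {\it network} $N$ consists of a datum with $\one\in\Lambda$, four points $u_i\in\C^a\times(\C^*)^E$ and constants $c_{ij}\neq0$, such that the translates $\ell_{ij}=c_{ij}\theta(\cdot+u_i+u_j)$ satisfy
\begin{equation}\label{plucker}
\ell_{12}\ell_{34}-\ell_{13}\ell_{24}+\ell_{14}\ell_{23}=0.
\end{equation}
Here $\theta=\theta_\sigma$ with $\sigma=\Lambda\cap\{0,1\}^E$, and repeated coordinates are allowed. The elements of $E$ are called {\it edges}, those of $S=\{1,2,3,4\}$ {\it terminals}.
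\end{defi}

Let $K$ be the field of meromorphic functions on $\C^a$. By (\ref{plucker}), $\ell=(\ell_{ij})$ is the Pl\"ucker vector of a plane in $K(y)^S$, which we also call $\ell$.

\begin{nota}\label{hat}{\it Terminals as variables.}
Put $\wh E=E\sqcup S$ and
$$\wh\Lambda=\Lambda\oplus\{m\in\Z^S:\textstyle\sum m_i=0\},\qquad \wh\sigma=\{D\cup\{i,j\}:D\in\sigma,\ i<j\}.$$
Lemma~\ref{cell} applies to $\wh\sigma$. We identify $\ell$ with the polynomial $\sum_{i<j}\ell_{ij}y_iy_j$, and treat vectors and trivectors similarly. This polynomial has the form (\ref{theta}) for $\wh\sigma$. Conversely, any polynomial of that form whose six coefficients satisfy (\ref{plucker}) is a network.

Let $\wh G$ be the semiabelian variety attached to $(B,\wh\Lambda,b)$. The divisor of the polynomial has trivial stabilizer in $\wh G$: compare first the divisors of the coefficients, and then use Lemma~\ref{cell}(i). The same holds for $\theta$ in $G$.

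By (\ref{sym}) there is an involution $\iota:(z,y)\mapsto(z_0-z,t/y)$ such that $y^{\one}\iota^*\ell$ is the Hodge dual of $\ell$, up to rescaling the four coordinates. So $\iota$ exchanges the planes $\ell$ and $\ell^\perp$.

A {\it unit} is a nowhere vanishing holomorphic function of $z$. We may change the $b_e$ by periods, or multiply $\vt$ by the exponential of a quadratic polynomial. After adjusting $q$, this only multiplies the polynomial and its variables by units. We call this {\it changing lifts}.
\end{nota}

\begin{nota}\label{sites}{\it Sites and classes.}
Let $Y\to B$ be the $(\PP^1)^E$-bundle with fiber coordinates $y_e$ defined by $b$. Sections of line bundles on $Y$ are polynomials in $y$ whose coefficients are theta functions. Their {\it classes} lie in ${\rm NS}(B)\oplus\Z^E$. Divisibility will always refer to $Y$, so the divisors $y_e=0$ and $y_e=\infty$ count. A vector of sections of the same class is {\it primitive} if its entries have no common divisor. A section of class zero is zero or a unit.

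A {\it site} is an edge or a factor of $B$. Each site has a natural class, namely that of $y_e=0$ or that of the principal polarization. Let $h_I$ be the sum of these classes over a set $I$ of sites, and $h$ the sum over all sites. Thus $\ell$ has class $h$.

If $\xi$ and a positive multiple of $h-\xi$ are effective, then $\xi=h_I$ for some $I$. Indeed, the symmetric endomorphism of $B$ attached to $\xi$ has its eigenvalues in $[0,1]$. They are algebraic integers, so it is an idempotent, and it splits off a product of factors.

Let $B_I$ be the product of the factors in $I$, and $b_n^I\in B_I$ the image of $b_n$. For $n\in\Z^{\wh E}$ put
$$\deg_I n=(n_{|I\cap\wh E},\,b^I_n);$$
here $I$ may also contain terminals. If a section involves no element of $I$, then all its monomials $y^n$ have the same $\deg_I$. This is because a numerically trivial line bundle on $B_I$ with a non-zero section is trivial.
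\end{nota}

\subsection{Reduced networks}
For $e\in\wh E$, write $\ell=\ell^{e,0}+y_e\ell^{e,1}$. We regard both coefficients as vectors of sections in the remaining variables. By symmetry their greatest common divisors have the same class.

\begin{defi}
A network is {\it reduced} if $\ell^{e,0}$ is primitive for every $e\in\wh E$.
\end{defi}

In a reduced network $\ell$ itself is primitive.

\begin{lemma}\label{reduction}
For every network $N$ there are a reduced network $\bar N$, whose sites are among those of $N$, a partition of $E\smallsetminus\bar E$ into possibly empty sets $I_c$, for $c\in\bar E\sqcup S$, and functions $R_c\in K(y_f:f\in I_c)^*$, with the following property. Up to a scalar factor, $\ell$ is obtained from $\bar\ell$ by the substitution $y_c\mapsto R_cy_c$.
\end{lemma}

\begin{proof}
Suppose that the greatest common divisor of $\ell^{e,0}$ has class $h_I\neq0$. Then
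$$\ell=F_0A_0+y_eF_1A_1,$$
where the $F_j$ are scalars of class $h_I$ and the $A_j$ involve no site of $I$. Reflect two terminal coordinates, different from $e$, so that $0\in\wh\sigma$. By Lemma~\ref{cell}(i), the factorization of $\ell^{e,0}$ gives $\wh\Lambda=\Lambda_1\oplus\Lambda_2\oplus\Z\one$, where $\Lambda_1$ is supported on $I$, while $x_e$ and $\deg_I$ vanish on $\Lambda_2$.

Change lifts so that the lift of $b^I$ vanishes on $\Lambda_2$. Keep only the terms of $\ell$ with exponent in $\Lambda_2\oplus\Z\one$, and delete from them the theta function of $B_I$ and the variables in $I$. The result is $A_0+y_eA_1$, up to multiplying the $A_j$ by units. It has the form (\ref{theta}) for the projection of $\wh\Lambda$ which forgets $I$. It satisfies (\ref{plucker}), because $\ell/F_0$ arises from it by rescaling $y_e$. So it is a network with fewer sites, and we iterate.
\end{proof}

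\subsection{Models}

\begin{nota}\label{models}
Give each edge $e$ two half-edges $e^-$ and $e^+$, and let $\HH$ be the set of half-edges and terminals. Call $1$, $2$ and the $e^+$ {\it inputs}, and $3$, $4$ and the $e^-$ {\it outputs}. Let $\V\subset K^{\HH}$ be the graph of a matrix $\M_0$ expressing outputs in terms of inputs. A {\it solution} is a vector $v\in\V\otimes K(y)$ with $v_{e^+}=y_ev_{e^-}$ for all $e$. Solutions are parametrized by $(v_1,v_2)$. We say that $\V$ is a {\it model} of $N$ if the solutions project onto the plane $\ell$.

Put $\Delta={\rm diag}(0,0,(y_e))$ and
$$\M(y)=(1-\M_0\Delta)^{-1}\M_0=\begin{pmatrix}T&t\\ s&m\end{pmatrix},$$
where $T$ has size $2\times2$. On solutions, $T$ gives $(v_3,v_4)$, and the row $s_e$ gives $v_{e^-}$. With $\partial_e=\partial/\partial y_e$ we have
\begin{equation}\label{darboux}
\partial_eT=t_es_e,\quad \partial_es_f=m_{fe}s_e,\quad\partial_et_f=t_em_{ef},\quad\partial_em_{fk}=m_{fe}m_{ek}.
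\end{equation}
Let $\delta=\det(1-\M_0\Delta)$. By Cramer's rule, $\delta s_e$ and $\delta t_e$ are polynomials not involving $y_e$.

If all $s_e\neq0$, the solutions {\it span} $\V$: they lie in no smaller subspace defined over $K$. Indeed, suppose $c+\sum c_fy_fs_f=0$, with $c$ and the $c_f$ defined over $K$. Setting $y=0$ gives $c=0$. Applying $\partial_e$, dividing by $s_e$ and setting $y=0$ gives $c_e=0$.
\end{nota}

\begin{nota}{\it Blocks.}
Let $\V=\bigoplus_wV_w$, with $V_w\subset K^w$, be the finest decomposition along a partition of $\HH$. The parts $w$ are the {\it blocks}. They are the vertices of a graph $\Gamma$, in which $e$ goes from the block of $e^-$ to the block of $e^+$.

For $J\subset w$, let $r(J)$ be the rank of the coordinates in $J$, and put
$$\lambda(J)=r(J)+r(w\smallsetminus J)-r(w).$$
This is the codimension, in the projection of $V_w$ to $K^J$, of the vectors supported on $J$. It is positive if $\emptyset\neq J\neq w$. We extend $r$ and $\lambda$ additively to subsets of $\HH$. A {\it basis} is a subset indexing a non-zero Pl\"ucker coordinate. A block is {\it uniform} if all its subsets of size $r(w)$ are bases.
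\end{nota}

\begin{nota}\label{curves}{\it Networks of curves.}
Let $C$ be a smooth curve and $w\subset C$ a set of $2r$ points. Let $L$ be a general line bundle of degree $g(C)-1+r$, trivialized along $w$. The Pl\"ucker coordinate of $H^0(L)\subset\C^w$ indexed by $Q$ vanishes exactly when $L(-Q)$ is effective. In the usual uniformization of the generalized Jacobian of $(C,w)$, it is therefore
\begin{equation}\label{riemann}
c_Q\,\vt\Big(z+\sum_{x\in Q}u_x\Big),\qquad c_Q\in\C^*,
\end{equation}
where the $u_x$ are the points of $w$ on a translate of $\pm C$; see \cite{Fay}. We call this the {\it evaluation space} of $(C,w)$, and allow its coordinates to be rescaled by exponentials of affine functions. It is uniform. For $C=\PP^1$ it is the graph of a Cauchy matrix.

A model is {\it geometric} if $\Gamma$ is connected, $H_1(\Gamma,\Z)=\Lambda$, the terminals lie in one block, and $B=\prod J(C_w)$ with $V_w$ the evaluation space of $(C_w,w)$. Gluing $e^-$ to $e^+$ then gives a nodal curve $X$ with four marked points on one component. A point $(z,y)$ defines a line bundle $L$ on $X$, and $\ell$ is the plane $H^0(X,L)\subset\C^S$. So $\ell_{ij}$ is an equation for the locus where $L(-i-j)$ has a section.

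The group of line bundles of multidegree zero, trivialized at the terminals up to a common scalar, is identified with $\wh G$. Indeed it maps to $\wh G$, by the triviality of stabilizers in \ref{hat}, and this map is an isomorphism on toric and abelian parts.

Conversely, a nodal curve with a balanced dual graph and four smooth points on one component gives a network in this way. For it, (\ref{plucker}) is Fay's identity.
\end{nota}

\begin{thm}\label{netthm}
Every reduced network has a geometric model whose graph is $4$-edge connected.
\end{thm}

With Lemma~\ref{reduction}, this classifies the trisecants of all Eulerian pairs. They all arise from curves by rescaling variables, as in Example~\ref{ex}(1).

\section{Proof of the Main Theorem}\label{proofsec}
We prove Theorem~\ref{netthm} in Subsections~\ref{pencils}--\ref{rational}, by induction on the number of sites. There $N$ is a reduced network, and all the results of these four subsections are assumed for reduced networks with fewer sites. Theorem~\ref{main} is deduced afterwards.

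\subsection{The pencil of an edge}\label{pencils}
For bivectors $A,A'$ put $W(A,A')=\sum_i(\mathbf e_i^*\lrcorner A)\otimes(\mathbf e_i\wedge A')$, where the $\mathbf e_i$ are the standard basis vectors. Then
$$W(\pi\wedge\alpha,\pi\wedge\beta)=\pi\otimes(\pi\wedge\alpha\wedge\beta).$$
So for two planes in a pencil, $W$ is the product of their intersection and their sum.

\begin{prop}\label{factor}
For every edge $f$ we have $W(\ell^{f,0},\ell^{f,1})=\pi_f\otimes\eta_f$, where the vector $\pi_f$ and the trivector $\eta_f$ are primitive of class $h-h_f$.
\end{prop}

\begin{proof}
By (\ref{plucker}), all combinations of $\ell^{f,0}$ and $\ell^{f,1}$ are decomposable. These two vectors are not proportional, since $\ell$ is primitive. So $W=F\,\pi\otimes\eta$, with $F\neq0$ and with $\pi,\eta$ primitive. The involution $\iota$ takes the pencil to its orthogonal, hence exchanges $\pi$ and the dual of $\eta$. As it acts trivially on classes, $\pi$ and $\eta$ have the same class. By \ref{sites}, this class is $h_O$ for a set $O$ of sites.

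Let $I\ni f$ be the complement of $O$. We must show that $I=\{f\}$, so suppose $\#I\ge2$. From now on we count the terminals in $O$. Put
$$\Lambda^O=\wh\Lambda\cap\ker\deg_I,\qquad\Lambda^I=\wh\Lambda\cap\ker\deg_O.$$

Call {\it splitting} an affine map which takes two values on $\wh\sigma$, such that the two corresponding parts of $\ell$ are each divisible by a section of class $h_I$. Since $N$ is reduced and $\#I\geq2$, Lemma~\ref{cell}(iii) gives:
\begin{equation}\label{order}
\text{the difference of the two values of a splitting has order $2$ or $3$.}
\end{equation}

\smallskip\noindent{\bf Step 1.} {\it We have $\wh\Lambda=\Lambda_I\oplus\Lambda_O$, with summands supported on $I$ and on $O$. Hence $\wh\sigma=\sigma_I\times\sigma_O$.}

Decompose $\ell$ into homogeneous parts for $\deg_I$. Each part is a section of class $h_I$ times a bivector $A$ of class $h_O$, which we call a {\it row}. The pencil is defined by the linear conditions of containing $\pi$ and of lying in $\eta$. Since $\pi$ and $\eta$ are homogeneous, every row lies in the pencil.

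Hence $W(A_j,A_k)=c_{jk}\,\pi\otimes\eta$ for any two rows, where $c_{jk}$ has class zero. The rows are not all proportional. It follows that every row is primitive, that proportional rows differ by a unit, and that three pairwise non-proportional rows satisfy
\begin{equation}\label{three}
c_{23}A_1+c_{31}A_2+c_{12}A_3=0
\end{equation}
with unit coefficients.

The three terms of (\ref{three}) are sections of the same line bundle. So monomials which cancel each other have coefficients with the same divisor, that is, they have the same $\deg_O$. Therefore three pairwise non-proportional rows belong to one coset of $\Lambda^I+\Lambda^O$. The same is true of two proportional rows. We conclude that either $\wh\sigma$ lies in a single coset, or the map to the set of cosets is a splitting. By (\ref{order}), $\Lambda^I+\Lambda^O$ has finite index in both cases. As $\wh\Lambda$ is saturated in $\Z^{\wh E}$, the claim follows.

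\smallskip
Let $\ell_O=\sum_{D\in\sigma_O}q(D)\vt_O(z+b_D)y^D$, where $\vt_O$ is the theta function of $B_O$. Let $\wh G_O$ be the corresponding group.

\smallskip\noindent{\bf Step 2.} {\it After changing lifts, there is $\xi\in\wh G_O$ of order $2$ or $3$ such that $\ell_O$ and $\xi^*\ell_O$ span the same module over the holomorphic functions of $z$ as the rows.}

Suppose first that $b^I(\Lambda_O)\neq0$. The map to the cosets is then a splitting, and it is given by $b^I$ on $\sigma_O$. So $b^I(\Lambda_O)$ is cyclic of order $\nu\in\{2,3\}$. Let $\epsilon$ be a lift of a generator. Change lifts so that $b^I(\Lambda_O)$ lifts into $\Z\epsilon$ and the theta function of $B_I$ has period $\nu\epsilon$. Then the two parts of $\ell_O$ are rows, and all rows are unit multiples of them. Take for $\xi$ a character of $\Lambda_O$ of order $\nu$ with kernel $\Lambda^O$.

Suppose now that $b^I(\Lambda_O)=0$, and take its lift to be zero. The rows are the translates $\psi(D)^*\ell_O$ with $D\in\sigma_I$, where $\psi:\Lambda_I\to\wh G_O$ is a homomorphism. Distinct values of $\psi$ give non-proportional rows. If $\psi$ takes two values on $\sigma_I$, it is a splitting, and we let $\xi$ be its non-zero value.

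Otherwise there is a single coset, so $\psi$ takes values in the torus $\Hom(\Lambda_O,\C^*)$. Choose three distinct values $1,\chi,\chi'$. By (\ref{three}), the points $(\chi(D),\chi'(D))$ with $D\in\sigma_O$ lie on a line $c_1+c_2X+c_3X'=0$, with all $c_j\ne0$. Replacing $D$ by $\one-D$ shows that they also lie on an irreducible conic $c_1+c_2'/X+c_3'/X'=0$. So $\chi$ takes two values. Every row is a combination of $\ell_O$ and $\chi^*\ell_O$, hence $\chi$ is a splitting. Take $\xi=\chi$.

\smallskip\noindent{\bf Step 3.} {\it No such $\xi$ exists.}

Introduce a new edge $f'$ and put $\ell'=\ell_O+y_{f'}\xi^*\ell_O$. This is a network with fewer sites than $N$. We check that it is reduced. The vector $\ell_O$ is primitive, because $W(\ell_O,\xi^*\ell_O)$ is. Let $e\in O$ be an edge or a terminal, and consider a common factor of $\ell'^{\,e,0}$. If it does not involve $y_{f'}$, it divides $\ell^{e,0}$, by Step 2. If it does, then all rows become proportional at $y_e=0$, and $\ell^{e,0}$ has a common factor involving the sites of $I$. Both are impossible.

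By induction $\ell'$ comes from a curve with $4$-edge connected dual graph. The edge $f'$ is a loop, with branches $x,x'$ on a component $C_w$. On the normalization at $f'$, the planes $\ell_O$ and $\xi^*\ell_O$ are $H^0(L(-x))$ and $H^0(L(-x'))$. So $\xi=\mathcal O(x-x')$, with its canonical trivialization at the terminals.

Let $\nu\leq3$ be the order of $\xi$. There is then a rational function with divisor $\nu(x-x')$, regular at the remaining nodes, and taking a single value at the terminals. It is constant on all components other than $C_w$. Now $C_w$ either carries the terminals, or is joined to their component by four edge-disjoint paths. So a function of degree $\nu\le3$ on $C_w$ takes the same value at four points, a contradiction.
\end{proof}

\subsection{Recovering the dual graph}
Normalize $\pi_f$ so that its factor of automorphy is that of $\theta$, up to a character. Define a linear form $s_f$ on the plane $\ell$ by
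$$\pi_f\wedge v=s_f(v)\,\ell.$$

\begin{lemma}\label{indep}
The forms $s_f$, for $f\in E$, and $v_i$, for $i\in S$, are pairwise independent on $\ell$.
\end{lemma}

\begin{proof}
For two terminals, use $\ell_{ij}\ne0$. For two edges, $\pi_e$ and $\pi_f$ are primitive of different classes, hence not proportional. If the $i$-th coordinate of $\pi_f$ vanished, the three $\ell_{ij}$ would have a common factor of degree one in $y_f$. Then $\ell^{i,1}$ would not be primitive.
\end{proof}

\begin{prop}\label{model}
The network has a model $\V$ whose solutions are the vectors with terminal part $v\in\ell$, $v_{f^-}=s_f(v)$ and $v_{f^+}=y_fs_f(v)$. Its Pl\"ucker vector $p$ can be normalized so that the following hold.
\begin{enumerate}[(i)]
\item $\ell_{ij}=\sum_{D\subset E}\pm\,p\big(\{i,j\}\cup D^-\cup(E\smallsetminus D)^+\big)\,y^D$.
\item After rescaling coordinates by exponentials of linear functions, there are points $u_x\in\C^a$ and constants $c_Q\in\C$ with $p(Q)=c_Q\vt(z+\sum_{x\in Q}u_x)$.
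\item The complement of a basis is a basis. Hence $\#w=2r(w)$ and $\lambda(J)=2r(J)-\#J$.
\end{enumerate}
\end{prop}

\begin{proof}
Use $v_1,v_2$ as coordinates on $\ell$, and let $\rho$ be one of the forms $v_3,v_4,s_f$. The value $\rho(\pi_e)$ does not involve $y_e$. For $\rho=s_f$ with $f\neq e$, this holds because $\ell$ is primitive, so that $s_f(\pi_e)$ is a section of class $h-h_e-h_f$. The other cases are clear. Hence $\partial_e\rho$ kills $\pi_e$, that is,
$$\partial_e\rho=m_{\rho e}s_e.$$
Compare mixed derivatives and use Lemma~\ref{indep}. This gives the Darboux equations $\partial_km_{\rho e}=m_{\rho k}m_{ke}$ for $k\neq e$, where $m_{ke}$ stands for $m_{s_ke}$. They also hold for $k=e$, since $\ell_{12}m_{\rho e}$ does not involve $y_e$ and $m_{ee}=-\partial_e\log\ell_{12}$.

So the forms $\rho$ and the coefficients $m_{\rho e}$ make up a matrix $\M(y)$ satisfying (\ref{darboux}). It is holomorphic where $\ell_{12}\neq0$, because there $s_e$ vanishes on no divisor. By uniqueness of solutions of (\ref{darboux}),
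\begin{equation}\label{resolvent}
\M(y)=\M(y^0)+\M(y^0)(\Delta-\Delta^0)\M(y)
\end{equation}
for any constant $y^0$ with $\ell_{12}(z,y^0)\not\equiv0$. Taking $y^0=0$ shows that the graph $\V$ of $\M(0)$ is a model with the stated solutions. These span $\V$, so $\V$ does not depend on the choice of the terminals $1,2$.

(i) The right-hand sides are Pl\"ucker coordinates of the plane $\ell$. As $\ell$ is primitive and has degree one in every variable, the factor of proportionality lies in $K$. We normalize it to be $1$.

(ii) By (\ref{resolvent}), $\V$ is the graph of $\M(y^0)$ over the coordinates $v_1,v_2,v_{e^+}-y^0_ev_{e^-}$. So $p$ is holomorphic where $\ell_{12}(z,y^0)\neq0$. Vary $y^0$ and the pair of terminals. As $\ell$ is primitive, $p$ is holomorphic outside codimension two, hence everywhere. Translation by a period transforms $\V$ by a constant diagonal matrix. So $p(Q)$ has the factor of automorphy of $\vt$, times a character depending affinely on $Q$. This gives (ii).

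(iii) Differentiating $T$ gives $t_f=\pm(\eta_{f,123},\eta_{f,124})/\ell_{12}$, up to a unit. For each $\alpha\in\ell^\perp$, the space $\V^\perp\otimes K(y)$ contains the vector with terminal part $\alpha$ and
$$\alpha_{f^+}=-(\alpha_3,\alpha_4)\,t_f,\qquad \alpha_{f^-}=-y_f\alpha_{f^+}.$$
Up to units, $\iota$ takes $\ell$ to $y^{-\one}$ times its dual, and $\eta_f$ to $y_fy^{-\one}$ times the dual of $\pi_f$. So it takes these vectors to the solutions of $\V$, up to a diagonal matrix over $K$. Hence $\iota^*\V^\perp$ is a rescaling of $\V$, and the two spaces have the same bases.
\end{proof}

\begin{prop}\label{graph}
The terminals lie in one block $w_0$. The graph $\Gamma$ is balanced and $4$-edge connected, and $H_1(\Gamma,\Z)=\Lambda$. Moreover, every block $w$ satisfies
\begin{equation}\label{conn}
\lambda(J)\geq2\qquad\text{for all } J\subset w \text{ with } 2\le\#J\le\#w-2.
\end{equation}
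\end{prop}

\begin{proof}
By Proposition~\ref{model}(i), every $D\in\wh\sigma$ defines a basis $Q(D)$, which contains half of each block. Varying the pair of terminals shows that all terminals lie in one block. Varying $D$ then shows that $\Gamma$ is balanced and that $\Lambda\subset H_1(\Gamma,\Z)$.

Conversely, let $\tau\in(\C^*)^E$ be trivial on $\Lambda$. The substitution $y\mapsto\tau y$ fixes $\ell$ and multiplies $\pi_f$ by a scalar $\chi_f$. So $\V$ is preserved by the diagonal matrix with entries $1$ at the terminals, $\chi_f$ at $f^-$ and $\tau_f\chi_f$ at $f^+$. Such a matrix is scalar on each block. Hence $\tau$ is a coboundary, and it is trivial on $H_1(\Gamma,\Z)$. This proves $H_1(\Gamma,\Z)=\Lambda$.

The graph is connected, since all $s_f\neq0$. Its cuts have even size. A cut $\{e,f\}$ would give $x_e=x_f$ on $\Lambda$, and then $\ell^{e,0}$ would vanish along $y_f=\infty$. So $\Gamma$ is $4$-edge connected.

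Suppose that $J$ violates (\ref{conn}). Then $\lambda(J)=1$, so $J$ and $w\smallsetminus J$ have odd size, at least $3$. The function $D\mapsto\#(Q(D)\cap J)$ takes on $\wh\sigma$ exactly the two values $(\#J\pm1)/2$. By Lemma~\ref{cell}(ii), its linear part is $\pm x_e$ for some $e\in\wh E$.

Join the terminals to a new vertex $\infty$, so that the cycle lattice becomes $\wh\Lambda$. Split $w$ into two vertices $J$ and $w\smallsetminus J$, joined by a new edge. This edge and $e$ form a cut. The side not containing $\infty$ contains one of the two new vertices, hence at least one edge. The Pl\"ucker coordinates of $V_w$ with $\#(Q\cap J)$ maximal, or minimal, are products of a function of $Q\cap J$ and a function of $Q\smallsetminus J$. So, by Proposition~\ref{model}(i), the variables on that side occur in $\ell^{e,0}$ only through a scalar factor. This contradicts primitivity.
\end{proof}

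\subsection{Recovering the components of positive genus}
Say that a factor $B'$ of $B$ {\it meets} a block $w$ if the images $u'_x\in B'$ of the points $u_x$, $x\in w$, are not all equal.

\begin{prop}\label{positive}
Every factor $B'$ meets exactly one block $w$, and no other factor meets $w$. Moreover $B'=J(C)$, and $V_w$ is an evaluation space of $C$.
\end{prop}

\begin{proof}
By Proposition~\ref{model}(ii), each three-term Pl\"ucker relation of $p$ is a relation as in Lemma~\ref{fay}, for four of the points $u_x$. It has zero, two or three non-zero terms.

If $B'$ meets a block, the matrix of that block has a non-zero entry whose input and output have different $u'$. Two such entries in different blocks would give a two-term relation contradicting Lemma~\ref{fay}(i). So $B'$ meets at most one block. It meets some block $w$, for otherwise a translate of its theta function would divide $\ell$.

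Similarly, $u'$ cannot be constant on $w\smallsetminus\{x\}$. Such a translate would then divide $\ell^{e,0}$, where $e$ is the edge or terminal of $x$.

Suppose that $u'$ has a fiber $J\subset w$ with $2\le\#J\le\#w-2$. Take a basis meeting $J$ in $r(J)$ elements. By (\ref{conn}), we can exchange two of its elements in $J$ for two elements outside $J$, and obtain another basis. The corresponding Pl\"ucker relation is non-zero. It involves two equal points and two points different from these, and it contradicts Lemma~\ref{fay}(i) or (ii). Therefore $u'$ is injective on $w$.

It follows that $V_w$ has no two-term relation. So, with respect to any basis, its matrix has no $2\times2$ submatrix with exactly one zero entry. As the block is indecomposable, all entries are non-zero, and $V_w$ is uniform.

By Lemma~\ref{fay}(ii), no other factor meets $w$, we have $B'=J(C)$, and any four of the $u'_x$ lie on a translate of $\pm C$. Two distinct such translates have at most two points in common, so all the $u'_x$ lie on one of them.

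Finally, compare the constants $c_Q$ with those of (\ref{riemann}). The linear relation among three pairwise independent functions is unique up to a scalar. Hence the entrywise ratio of the two matrices is a constant matrix of rank one, and the two spaces differ by a rescaling.
\end{proof}

\subsection{Recovering the rational components}\label{rational}

\begin{prop}\label{cauchy}
If no factor of $B$ meets $w$, then $V_w$ is an evaluation space of $\PP^1$.
\end{prop}

\begin{proof}
By Proposition~\ref{model}(ii), we may assume that $V_w$ is defined over $\C$. If $\#w=4$, it is uniform by (\ref{conn}), and we are done. Let $\#w\geq6$.

There is a simple directed cycle $\gamma$ through $w$ such that either $w=w_0$, or $w$ is joined to $w_0$ by four edge-disjoint paths in $\Gamma\smallsetminus\gamma$. Indeed, if $w\neq w_0$, Menger's theorem gives two edge-disjoint simple directed paths from $w_0$ to $w$. By balance, their complement contains two such paths back. What remains is balanced and still has an edge at $w$.

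Let $N^0$ be the network obtained by setting $y_e=0$ for $e\in\gamma$, and let $N^1$ be the coefficient of $y^\gamma$ in $\ell$. As $\gamma\in\Lambda$ and $q$ is quadratic, $N^1$ is a translate of $N^0$. By Proposition~\ref{model}(i), $N^0$ has the model obtained from $\V$ by imposing $v_{e^+}=0$ and forgetting $v_{e^-}$, for $e\in\gamma$. Exchanging the two signs gives a model of $N^1$.

Consider a block $w'$ on $\gamma$, where $\gamma$ uses the input $x$ and the output $x'$. The corresponding space for $N^0$ has rank function $r^0(J)=r(J\cup x)-1$. For a non-empty proper subset $J$ of $w'\smallsetminus\{x,x'\}$, Proposition~\ref{model}(iii) and (\ref{conn}) give
$$2r^0(J)-\#J=\lambda(J\cup x)-1\geq1,\qquad \lambda^0(J)=\tfrac12\big(\lambda(J\cup x)+\lambda(J\cup x')\big)-1.$$
Suppose that $J$ and its complement have at least two elements. If $\#J$ is even, the two terms in the last bracket are odd, hence at least $3$. If $\#J$ is odd, their sum is at least $\lambda(J)+\lambda(J\cup\{x,x'\})\geq6$, by submodularity. So the new space is again a block satisfying (\ref{conn}). The same holds for $N^1$.

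After translating, we have two models of $N^0$ to which Lemma~\ref{rigid} below applies. Hence their blocks at $w$ are uniform and differ by a rescaling. Specializing $z$, we may take the rescaling $\alpha$ to be constant. Let $M$ be the matrix of $V_w$, and let $x,x'$ now refer to $w$. We obtain
\begin{equation}\label{displace}
M_{ij}-\frac{M_{ix}M_{x'j}}{M_{x'x}}=\frac{\alpha_i}{\alpha_j}M_{ij},\qquad M_{ij}\neq0,
\end{equation}
for all outputs $i\neq x'$ and all inputs $j\neq x$.

By (\ref{conn}), any three coordinates are independent on $V_w$, and also on $V_w^\perp$. In particular $M_{ix}\ne0$ for some $i\neq x'$. If another entry of the column $x$ vanished, (\ref{displace}) would make all the $\alpha_j$ equal. The row $x'$ would then be a multiple of the row $i$ outside the column $x$, so the coordinates $i,x,x'$ would be dependent. Hence the column $x$ has no zero entry. Dually, neither has the row $x'$.

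Now (\ref{displace}) shows that, after rescaling, $M_{ij}=\alpha_j/(\alpha_j-\alpha_i)$ for all $i,j$, where $\alpha_x=\infty$ and $\alpha_{x'}=0$. This is a Cauchy matrix. The points $\alpha$ are distinct, because no two rows and no two columns are proportional.
\end{proof}

It remains to prove the lemma used above. We keep the notation of Lemma~\ref{reduction}, and say that the edges of $I_c$, and $c$ itself, {\it lie over} $c$.

\begin{lemma}\label{rigid}
Let $N'$ be a network with fewer sites than $N$. Let $\bar N$ be a reduction of it, and $\bar\V$ the model of $\bar N$ given by Proposition~\ref{model}. Let $\V'$ be a model of $N'$ with all terminals in one block $w_0$. Assume that every block $w'$ has size $2r(w')$, satisfies (\ref{conn}), and has $2r(J)>\#J$ for $\emptyset\neq J\subsetneq w'$.

Let $w$ be a block equal to $w_0$, or joined to it by four edge-disjoint paths. Send $f^\pm$ to $c^\pm$ if $f$ lies over an edge $c$, and send everything lying over a terminal to that terminal. Then $w$ maps bijectively onto a block $\bar w$ of $\bar\V$, and $V'_w$ is a rescaling of the uniform space $\bar V_{\bar w}$.
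\end{lemma}

\begin{proof}
By induction the blocks of $\bar\V$ are uniform, of size at least $4$, and Lemma~\ref{indep} holds for $\bar N$.

Let $F$ be the set of edges with $s_f=0$. By (\ref{darboux}), the outputs $F^-$ depend only on the inputs $F^+$. So $J=F^-\cup F^+$ has $2r(J)=\#J$, and it is a union of blocks. For the edges with $t_f=0$, the same holds for the complement of $J$. We may discard the connected components of the graph which do not contain $w_0$, as they do not affect the solutions. Then all $s_f$ and $t_f$ are non-zero.

Let $v$ be a solution of $\V'$, and $\bar v$ the corresponding solution of $\bar\V$. If $f$ lies over $c$, the equation $\partial_fT=t_fs_f$ shows that $v_{f^-}$ is a multiple of $\bar v_{c^-}$, or of $\bar v_c$ when $c$ is a terminal. We claim more precisely that, for each coordinate $x$ lying over $c$,
\begin{equation}\label{phi}
v_x=\phi_x\,\bar v_{\bar x},\qquad\phi_x\in K(y_f:f\in I_c)^*,
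\end{equation}
where $\bar x$ is one of $c^-,c^+$, or is the terminal $c$.

First let $k$ be an edge lying over $c'\neq c$. The solution with $v_{k^-}=0$ can be taken independent of $y_k$. The corresponding $\bar v$ vanishes at $c'$, so it is also independent of $y_k$. By Lemma~\ref{indep} it does not vanish at $c$. Hence $\phi_x$ does not involve $y_k$.

Next let $c$ be an edge. Both $\delta^2\partial_cT$ and $\bar\delta^2\partial_cT$ are independent of $y_c$. Hence so are $\delta/\bar\delta$ and $v_{c^-}/\bar v_{c^-}$. For $f\in I_c$ we have $t_fs_f=y_c(\partial_f\log R_c)\,t_cs_c$. The ratios $s_f/s_c$ and $t_f/t_c$ are polynomials in $y_c$, by \ref{models}. So $s_f/s_c$ is a monomial in $y_c$, of degree $0$ or $1$. Accordingly we take $\bar x=c^-$ or $\bar x=c^+$ for both halves of $f$. This proves (\ref{phi}).

Since solutions span, $\V'$ is spanned by the vectors $(\phi_x\bar v_{\bar x})_x$, where $\bar v\in\bar\V$ and the variables in the $\phi_x$ are given general values. In particular every block of $\V'$ lies over one block of $\bar\V$.

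Let $J$ be the fiber of $x\mapsto\bar x$ over some element $\bar x$. It consists of $\bar x$ and of both halves of some edges. Choose $\bar v$ with $\bar v_{\bar x}=1$ which vanishes at the other half of $c$, if there is one. Varying only the variables in $I_c$ shows that $\lambda(J)\le1$. So $J$ splits at most one block, and by (\ref{conn}) one of the two parts is a single element.

Suppose $\#(J\cap w)\geq2$. Then $J$ differs by at most one element from a union $U$ of blocks containing $w$. The terminals in $U$ and the edges with just one end in $U$ number at most two in total. So $U$ does not contain $w_0$, and it is separated from $w_0$ by at most two edges. This contradicts the choice of $w$.

Hence $w$ injects into a block $\bar w$, and $V'_w$ contains a rescaled projection of $\bar V_{\bar w}$. As $\bar V_{\bar w}$ is uniform, $\min(\#w,\#\bar w/2)\leq\#w/2$. So the injection is a bijection, and the two spaces agree up to rescaling.

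Finally, if $x\in w$ and $J$ is its fiber, then $J\smallsetminus\{x\}$ is a union of blocks. It therefore has as many inputs as outputs. So $x$ and $\bar x$ are both inputs or both outputs, and the bijection is the stated one.
\end{proof}

Propositions~\ref{graph}, \ref{positive} and \ref{cauchy} complete the proof of Theorem~\ref{netthm}.

\subsection{Trisecant criterion: proof of the sufficient condition}
Let $p_1,p_2,p_3$ be a non-trivial trisecant of a $3$-connected Eulerian pair. Choose lifts of the $p_k$, and points $u_1,\dots,u_4$ with sum zero such that $u_1+u_{k+1}=p_k$. The collinearity relation becomes (\ref{plucker}), so we have a network. The differences $u_i-u_j$ are the points $\pm p_k\pm p_l$.

This network is reduced. Indeed, let $e\in E$. By Lemma~\ref{cell}(i), no other coordinate is constant on the face $x_e=0$ of $\sigma$. So $\theta_{|y_e=0}$ has no boundary divisor as a factor, and it is irreducible by $3$-connectedness. If $\ell^{e,0}$ were not primitive, its six entries would have the same divisor. The $u_i-u_j$ would then lie in the stabilizer $T_e$ of that divisor, and the trisecant would be trivial. For $e\in S$, the irreducibility of $\theta$ gives in the same way $u_i=u_j$ in $G$ for some $i\neq j$. This is impossible, as the $\kappa(p_k)$ are distinct.

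By Theorem~\ref{netthm}, the network comes from a curve $X$ with $H_1(\Gamma_X,\Z)=\Lambda$ and $J(X^\nu)=B$. Its dual graph is balanced and $4$-edge connected, so $X$ is stable of genus $g$.

Let $(B,\Lambda,b^X,q^X)$ be a datum of $\tgb(X)$. Sending $(z,y)$ to $L$ twisted down by the first two terminals defines a map to $\Pic^{\underline d}X$, where $\underline d$ is the multidegree of the balanced orientation. This map is equivariant for $\Hom(\Lambda,\C^*)$, and it lifts the identification of the abelian parts. By \ref{curves} and Fact~\ref{jac}(iii), it pulls the theta divisor of $X$ back to the divisor of $\ell_{12}$, which is a translate of $\theta$. After a translation, Fact~\ref{data} therefore gives
$$\theta(z,y)=\alpha_0(z)\sum_{D\in\sigma}q^X(D)\,\vt(z+b^X_D)\,(\alpha(z)y)^D,$$
for some units $\alpha_0$ and $\alpha=(\alpha_e)$.

Comparing the divisors of the coefficients, we find that $b$ and $b^X$ induce the same map $\Lambda\to B$. Choose the same lifts. Then $q/q^X$ agrees on $\sigma$ with an affine function. By Lemma~\ref{quad} and Fact~\ref{data}, our pair is isomorphic to $\tgb(X)$. \qed

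\subsection{Trisecant criterion: proof of the necessary condition}
Let $\tgb(X)$ be $3$-connected and Eulerian. It is not a product, so by Fact~\ref{jac}(ii) we may assume that $X$ has no separating node. Then $\Gamma_X$ has a balanced orientation.

Choose four general points on a component $C_w$. By \ref{curves} they give a linear relation among $\kappa(p_1),\kappa(p_2),\kappa(p_3)$, where the $p_k\pm p_l$ are the differences of the four points in $J(X)$.

These differences are non-zero and lie in no $T_e$. This is clear if $C_w$ has positive genus. If $C_w$ is rational, it has valence at least $4$, so two edge-disjoint cycles pass through it. They define two characters which are multiplicatively independent on $C_w$.

Since the divisor of $\theta$ is irreducible with trivial stabilizer, the $\kappa(p_k)$ are distinct. So we have a non-trivial trisecant, and Theorem~\ref{main} is proved. \qed

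\section{The image of the Torelli morphism}\label{image}

\subsection{Arbitrary stable curves}

\begin{thm}\label{schottky}
A pair of dimension $g\geq2$ lies in $\tgb(\overline M_g)$ if and only if it is a boundary pair of a $3$-connected Eulerian pair having a non-trivial trisecant. The latter can be taken of dimension less than $7g$.
\end{thm}

\begin{proof}
The condition is sufficient, by Theorem~\ref{main} and Fact~\ref{jac}(ii).

Conversely, let $X$ be stable of genus $g$, and choose a spanning tree of $\Gamma_X$. It has at most $2g-3$ edges. Add two new edges parallel to each of them. The vertices of odd valence are even in number, so they are the vertices of odd valence of some subgraph of the tree. Add one more edge parallel to each edge of this subgraph. In the resulting graph all valences are even. Every cut has at least three edges, hence at least four.

Realize the new edges by gluing pairs of smooth points of $X$. We obtain a stable curve $X'$ of genus at most $g+3(2g-3)<7g$. Its pair is Eulerian. Its orbits of codimension one are open orbits for the normalizations of $X'$ at one node, which are connected and have no separating node. So the pair is $3$-connected, by Fact~\ref{jac}(iii). It has a non-trivial trisecant, by Theorem~\ref{main}. Finally $X$ is a partial normalization of $X'$, so $\tgb(X)$ is a boundary pair of it.
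\end{proof}

\begin{remark}
For a given $g$, only finitely many dicings occur in Theorem~\ref{schottky}, and the larger pair has the same abelian part as the given one. The criterion thus consists of finitely many explicit systems of theta identities, namely the coefficients of (\ref{plucker}). The unknowns are the trisecant and the extensions of $b$ and $q$ to the larger lattice. Example~\ref{ex} shows that, in general, one trisecant identity on the given pair cannot replace them.
\end{remark}

\begin{remark}
Being matroidal is necessary for a compactified Jacobian, and in Theorem~\ref{main} we assumed it. We do not know whether it follows from the existence of a non-trivial trisecant, for a $3$-connected pair with a centrally symmetric maximal cell.
\end{remark}

\begin{thebibliography}{AFMS23}

\bibitem[APP26]{APP} Abreu, A.; Pacini, M.; Pagani, N.: {\it Extending Andreotti's proof of Torelli's theorem to nodal curves.} arXiv:2609.17502.

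\bibitem[AFMS23]{AFMS} Agostini, D.; Fevola, C.; Mandelshtam, Y.; Sturmfels, B.: {\it KP solitons from tropical limits.} J. Symbolic Comput. 114 (2023), 282--301.

\bibitem[AV22]{AV} Al Ahmadieh, A.; Vinzant, C.: {\it Determinantal representations and the image of the principal minor map.} arXiv:2205.05267.

\bibitem[Ale02]{Ale1} Alexeev, V.: {\it Complete moduli in the presence of semiabelian group action.} Ann. of Math. 155 (2002), 611--708.

\bibitem[Ale04]{Ale2} Alexeev, V.: {\it Compactified Jacobians and Torelli map.} Publ. RIMS 40 (2004), 1241--1265.

\bibitem[AN99]{AN} Alexeev, V.; Nakamura, I.: {\it On Mumford's construction of degenerating abelian varieties.} Tohoku Math. J. 51 (1999), 399--420.

\bibitem[ACGH]{ACGH} Arbarello, E.; Cornalba, M.; Griffiths, P. A.; Harris, J.: {\it Geometry of algebraic curves. Vol. I.} Springer, 1985.

\bibitem[BMV11]{BMV} Brannetti, S.; Melo, M.; Viviani, F.: {\it On the tropical Torelli map.} Adv. Math. 226 (2011), 2546--2586.

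\bibitem[Cap09]{Cap} Caporaso, L.: {\it Geometry of the theta divisor of a compactified Jacobian.} J. Eur. Math. Soc. 11 (2009), 1385--1427.

\bibitem[CV11]{CV} Caporaso, L.; Viviani, F.: {\it Torelli theorem for stable curves.} J. Eur. Math. Soc. 13 (2011), 1289--1329.

\bibitem[Deb86]{Deb1} Debarre, O.: {\it Sur la d\'emonstration de A. Weil du th\'eor\`eme de Torelli pour les courbes.} Compositio Math. 58 (1986), 3--11.

\bibitem[Deb97]{Deb2} Debarre, O.: {\it Trisecant lines and Jacobians, II.} Compositio Math. 107 (1997), 177--186.

\bibitem[ER94]{ER} Erdahl, R. M.; Ryshkov, S. S.: {\it On lattice dicing.} European J. Combin. 15 (1994), 459--481.

\bibitem[Fay73]{Fay} Fay, J. D.: {\it Theta functions on Riemann surfaces.} Lecture Notes in Mathematics 352, Springer, 1973.

\bibitem[FM22]{FM} Fevola, C.; Mandelshtam, Y.: {\it Hirota varieties and rational nodal curves.} arXiv:2203.00203.

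\bibitem[Gun82]{Gun} Gunning, R. C.: {\it Some curves in abelian varieties.} Invent. Math. 66 (1982), 377--389.

\bibitem[Ji26]{Ji} Ji, Z.: {\it Tropical Matsusaka and Matsusaka--Ran criteria.} arXiv:2608.30148.

\bibitem[Kri10]{Kri} Krichever, I.: {\it Characterizing Jacobians via trisecants of the Kummer variety.} Ann. of Math. 172 (2010), 485--516.

\bibitem[MV12]{MV} Melo, M.; Viviani, F.: {\it Comparing perfect and 2nd Voronoi decompositions: the matroidal locus.} Math. Ann. 354 (2012), 1521--1554.

\bibitem[Sch86]{Sch} Schrijver, A.: {\it Theory of linear and integer programming.} Wiley, 1986.

\bibitem[Sey86]{Sey} Seymour, P. D.: {\it Triples in matroid circuits.} European J. Combin. 7 (1986), 177--185.

\bibitem[Wel84]{Wel} Welters, G. E.: {\it A criterion for Jacobi varieties.} Ann. of Math. 120 (1984), 497--504.

\end{thebibliography}
\end{document}
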